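\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\capa}{\mathrm{cap}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\cO{\mathcal O}

\begin{document}

\title{Pythagoras numbers of arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated domain of dimension $2$ has finite Pythagoras number as soon as $1$ is a sum of two or more nonzero squares in it. For orders in Galois extensions of $\Q(x)$, we show that finiteness is governed by the capacity of the real locus, with threshold $1$.
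\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sums of squares in finitely generated rings}

Let $A$ be a commutative ring. The \textit{length} of a sum of squares in $A$ is the least number of squares needed to write it, and the \textit{Pythagoras number} $p(A)\leq+\infty$ is the supremum of these lengths. We study when $p(A)$ is finite, for $A$ a finitely generated $\Z$-algebra.

Lagrange's theorem gives $p(\Z)=4$. Every order in a number field has finite Pythagoras number. This number can be arbitrarily large \cite{ScharlauR}, but it is bounded in terms of the degree \cite{KY}. Choi, Dai, Lam and Reznick \cite{CDLR} initiated the study of higher dimensions. Their results imply that $p(A)=+\infty$ if $A$ is a finitely generated domain of Krull dimension $\geq 4$ with formally real fraction field. They also discovered that $p(\Z[x])=+\infty$, although $p(\Q[x])=5$ by Pourchet's theorem \cite{Pourchet}.

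This leaves the question of which rings of dimension $2$ behave like $\Z[x]$. Their fraction fields give no indication, as these always have Pythagoras number $\leq 5$ \cite{Benoist}. The parallel question for surfaces over $\R$ is studied in \cite{BK,OSZ}, where further examples with infinite Pythagoras number are constructed. Our main result is a finiteness theorem. It requires no regularity or compactness assumption.

\begin{thm}
\label{main1}
Let $A$ be a finitely generated domain of Krull dimension $2$. If $1$ is a sum of two or more nonzero squares in $A$, then $p(A)<+\infty$.
\end{thm}

Theorem \ref{main1} applies to $\Z[x,y]/(x^2+y^2-1)$. It also shows that inverting a single prime number in any finitely generated domain of dimension $2$ makes its Pythagoras number finite. Other cases are listed in Corollary \ref{cases}.

\subsection{The capacity of the real locus}
\label{parcap}

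Let $A$ be a domain that contains $\Z[x]$ and is finite over it. A \textit{point above} $t\in\R$ is a ring morphism $A\to\C$ sending $x$ to $t$. It is \textit{real} if its image lies in $\R$. Define
\begin{align*}
E&:=\{t\in\R\mid\textrm{some point above $t$ is real}\},\\
E'&:=\{t\in\R\mid\textrm{all points above $t$ are real}\}.
\end{align*}
These sets are semialgebraic. They are closed because a finite morphism of complex curves onto the affine line is proper and open. We write $\capa$ for the logarithmic capacity, with the value $+\infty$ on unbounded semialgebraic sets.

\begin{thm}
\label{main2}
Let $A$ be a domain that contains $\Z[x]$ and is finite over it.
\begin{enumerate}[label=(\roman*)]
\item If $\capa(E)<1$, then $p(A)<+\infty$.
\item If $\capa(E')>1$, then $p(A)=+\infty$.
\end{enumerate}
\end{thm}

If $\Frac(A)/\Q(x)$ is Galois, then $E$ and $E'$ have the same capacity. For example, when $A=\Z[x,y]/(y^2-F(x))$, both are equal to $\{F\geq 0\}$. Away from the threshold, the condition in Theorem \ref{main1} is then necessary as well as sufficient.

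\begin{cor}
\label{Galois}
In the setting of Theorem \ref{main2}, assume that $\Frac(A)/\Q(x)$ is Galois and that $\capa(E)\neq 1$. Then the three conditions below are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $p(A)<+\infty$;
\item $\capa(E)<1$;
\item $1$ is a sum of two or more nonzero squares in $A$.
\end{enumerate}
\end{cor}

For circles, we can also treat the threshold.

\begin{cor}
\label{circles}
Let $d\geq 1$ be an integer. The ring $\Z[x,y]/(x^2+y^2-d)$ has finite Pythagoras number if and only if $d\leq 3$.
\end{cor}

We do not obtain a classification of all rings of dimension $2$. If $\Frac(A)/\Q(x)$ is not Galois, one may have $\capa(E')<1<\capa(E)$, and Theorem \ref{main2} is then silent. We also leave the case of capacity $1$ open in general. It is tied to an old difficulty, namely deciding whether an interval of length $4$ with nonintegral endpoints contains infinitely many full sets of conjugate algebraic integers (see \cite[\S 1.6]{Serre}).

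\subsection{Outline of the proofs}

The hypothesis of Theorem \ref{main1} provides a nonzero $y\in A$ such that $1-4y^2$ is a sum of squares. Let $f\in A$ be a sum of squares. In this outline, call an element \textit{short} if it is a sum of a number of squares that does not depend on $f$. Pourchet's theorem implies that $K^2f$ is short for some integer $K\geq 1$ over which we have no control. The whole problem is to remove this denominator.

We first write $f=\sigma+y^2q$, where $\sigma$ is short and $q$ is a signed sum of boundedly many squares, each dominated by a multiple of $f$. This rests on a theorem of Icaza on sums of squares of integral linear forms, and on the fact that the space of elements dominated by $f$ is almost stable under multiplication by a suitable coordinate $x$. It follows that $(1+Ky^2)f$ is short as well, for a suitable $K$.

We then approximate $(1+Ky^2)^{-1/2}$ on $|y|\leq\frac12$ by some $a\in\Z[y]$ congruent to $1$ modulo $K$. The error $\varepsilon:=1-(1+Ky^2)a^2$ is small and divisible by $K$, and
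$$f=(1+\varepsilon)\,a^2\,(1+Ky^2)f+\varepsilon^2f.$$
An openness statement (Proposition \ref{open}) shows that $1+\varepsilon$ is short. Hence so is $f$.

\vspace{1em}

Approximating local solutions and absorbing the error by an openness statement is the method of Pourchet \cite{Pourchet} and Benoist \cite{Benoist} over fields. There, openness is $p$-adic and comes from a local criterion for sums of four squares (see \cite[Proposition 2.9]{Benoist}). Here it is archimedean and comes from explicit identities over $\Z$. Bounded functions and geometric series are also the tools with which Kowalczyk \cite{Kowalczyk} bounds the higher Pythagoras numbers of real curves.

To prove Theorem \ref{main2}\,(ii), we adapt the construction $f\mapsto 1+fG^2$ of \cite[\S 4]{CDLR}. The polynomial $G$ must have a totally real zero locus and be large on the real locus. Robinson's method \cite{Robinson} supplies such polynomials when the capacity exceeds $1$.

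\subsection{Structure of the article}

Section \ref{secrat} derives from Pourchet's theorem the facts that we need about $A\otimes\Q$, and proves the openness statement. The decomposition $f=\sigma+y^2q$ is obtained in Section \ref{secint}. Section \ref{seclong} constructs sums of squares of large length. The results stated above are proven in Section \ref{secmain}.

\subsection{Notation}

We let $\Sigma_m(A)$ be the set of sums of $m$ squares in $A$, and $\Sigma(A)$ be the union of these sets. Nonnegative integers lie in $\Sigma_4(A)$, and Euler's identity gives $\Sigma_4(A)\cdot\Sigma_{4m}(A)\subset\Sigma_{4m}(A)$. We set $A_\Q:=A\otimes\Q$. The \textit{real locus} of $A$ is the space of ring morphisms $A\to\R$.

An \textit{arithmetic surface} is, by abuse of language, a finitely generated domain $A$ of characteristic $0$ and Krull dimension $2$. Its fraction field $F$ has transcendence degree $1$ over $\Q$. If $S$ is a subset and $\Lambda$ an additive subgroup of $F$, then $S\Lambda$ is the additive group generated by the products of an element of $S$ and an element of $\Lambda$.

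\section{Consequences of Pourchet's theorem}
\label{secrat}

Throughout Sections \ref{secrat} and \ref{secint}, we fix an arithmetic surface $A$ with fraction field $F$. The goals of this section are Propositions \ref{face} and \ref{open}.

\subsection{Rational coefficients}

We start by choosing a coordinate.

\begin{lem}
\label{coord}
There exists $x\in A$ such that $A_\Q$ is finite over $\Q[x]$ and $A/\ell A$ is finite over $\F_\ell[x]$ for all prime numbers $\ell$.
\end{lem}

\begin{proof}
By Noether normalization, $A[1/N]$ is finite over $\Z[1/N][x_0]$ for some $N\geq 1$ and $x_0\in A$. The rings $A/\ell A$ have dimension $\leq 1$. Noether normalization and the Chinese remainder theorem thus give $x_1\in A$ such that $A/\ell A$ is finite over $\F_\ell[x_1]$ for all $\ell\mid N$. Set $x:=x_1+Nx_0^k$. It has the required property at the primes $\ell\mid N$.

Choose a relation $x_1^d+\sum_{i<d}a_i(x_0)x_1^i=0$, where the polynomials $a_i$ have coefficients in $\Z[1/N]$, and take $k$ larger than their degrees. Substituting $x-Nx_0^k$ for $x_1$ yields an equation for $x_0$ over $\Z[1/N][x]$ with leading coefficient $(-N)^d$. So $A[1/N]$ is finite over $\Z[1/N][x]$.
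\end{proof}

We fix such an $x$, and let $n$ be the rank of the free $\Q[x]$-module $A_\Q$. The next lemma is a standard extension of Pourchet's theorem to matrices (compare \cite{BLOP}).

\begin{lem}
\label{matrix}
Let $G\in M_n(\Q[x])$ be symmetric and positive semidefinite at all points of $\R$. Then $G=\sum_{i=1}^{5n}v_iv_i^T$ for some $v_i\in\Q[x]^n$.
\end{lem}

\begin{proof}
Nonnegative elements of $\Q(x)$ are sums of $5$ squares \cite{Pourchet}. Diagonalizing $G$ over $\Q(x)$, we find $b_1,\dots,b_n\in\Q(x)^{5n}$ whose Gram matrix for the standard form is $G$. They lie in a $\Q[x]$-lattice $L\subset\Q(x)^{5n}$ of full rank on which the form is $\Q[x]$-valued, and we choose $L$ maximal with this property.

By maximality, the localization of $L$ at a prime $\pi$ is of the form $L_0\perp\langle\pi\rangle L_1$, with $L_0$ and $L_1$ unimodular and $L_1$ anisotropic modulo $\pi$. The second residue of the standard form vanishes, so $L_1=0$. Hence $L$ is unimodular. By Harder's theorem \cite[Chap.\,6, Theorem 3.3]{ScharlauW}, it is extended from a form over $\Q$. This form becomes standard over $\Q(x)$, so it is standard. Expressing the $b_j$ in an orthonormal basis of $L$ proves the lemma.
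\end{proof}

Fix a basis $e=(e_1,\dots,e_n)^T$ of $A_\Q$ over $\Q[x]$. If $h_i\in A_\Q$ has coordinate vector $v_i$, then $\sum h_i^2=e^T(\sum v_iv_i^T)e$. Lemma \ref{matrix} therefore shows that $p(A_\Q)\leq 5n$. Clearing denominators, we get the following statement.

\begin{cor}
\label{denom}
If $f\in A\cap\Sigma(A_\Q)$, then $D^2f\in\Sigma_{5n}(A)$ for all sufficiently divisible integers $D\geq 1$.
\end{cor}

\subsection{Elements dominated by a sum of squares}

For a $\Q$-subspace $V\subset F$, set
$$\delta(V):=\dim_\Q\big((V+xV)/V\big).$$
This is also the codimension of $\{h\in V\mid xh\in V\}$ in $V$, so $\delta(V\cap W)\leq\delta(V)+\delta(W)$. If $\Lambda\subset F$ is a subgroup, we set $\delta(\Lambda):=\delta(\Q\Lambda)$. For $f\in\Sigma(A_\Q)$, define
$$V_f:=\{h\in A_\Q\mid Kf-h^2\in\Sigma(A_\Q)\textrm{ for some integer }K\geq 1\}.$$
This is a $\Q$-subspace of $A_\Q$, because $2h^2+2h'^2-(h+h')^2$ is a square.

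\begin{prop}
\label{face}
For all $f\in\Sigma(A_\Q)$, one has $\delta(V_f)\leq n$.
\end{prop}

\begin{proof}
Take $h_0,\dots,h_n\in V_f$, with coordinate vectors $v_0,\dots,v_n\in\Q[x]^n$. We must find $c_i\in\Q$, not all zero, such that $h:=\sum c_ih_i$ satisfies $xh\in V_f$.

Let $\cO_\infty\subset\Q(x)$ be the local ring at infinity. The module $L:=\sum\cO_\infty v_i$ is free of rank $\leq n$, so $\dim_\Q L/x^{-1}L\leq n$. Choose the $c_i$ so that $v:=\sum c_iv_i$ lies in $x^{-1}L$. We can then write $xv=\sum a_iv_i$ in two ways: with $a_i=c_ix$, and with $a_i\in\cO_\infty$. Apply the Cauchy--Schwarz inequality to the second expression near infinity, and to the first on the remaining bounded interval. This shows that $K\sum v_iv_i^T-x^2vv^T$ is positive semidefinite on $\R$ for a large integer $K$. By Lemma \ref{matrix}, one has $K\sum h_i^2-(xh)^2\in\Sigma(A_\Q)$. Hence $xh\in V_f$.
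\end{proof}

\subsection{Elements close to \texorpdfstring{$1$}{1}}

Near $1$, the denominator in Corollary \ref{denom} can be removed at a bounded cost.

\begin{lem}
\label{oneminus}
If $v\in A$ and $1-4v^2\in\Sigma(A_\Q)$, then $1-v^2\in\Sigma_{8n+14}(A)$.
\end{lem}

\begin{proof}
Choose $D\geq 1$ with $D^2(1-4v^2)\in\Sigma_{8n}(A)$, and a power $N$ of $2$ with $N\geq 2$ and $2^N\geq 2D^2$. For $t\in\Sigma_2(A)$, the element
$$\Pi(t):=(1+t)(1+t^2)(1+t^4)\cdots(1+t^{N/2})$$
lies in $\Sigma_4(A)$, and $(1-t)\Pi(t)=1-t^N$. Taking $t=4v^2$, we see that $D^2(1-4^Nv^{2N})\in\Sigma_{8n}(A)$.

Now set $t:=2v^2$, $s:=2t^N$ and $u:=D^2s$. Then
$$D^2(1-u)=D^2(1-4^Nv^{2N})+D^2(4^N-2^{N+1}D^2)v^{2N}\in\Sigma_{8n+4}(A).$$
As $s\in\Sigma_2(A)$ and $1-u=(1-u)^2+u(1-u)$, it follows that
$$1-s=(1-u)^2+s\cdot D^2(1-u)+(D^2-1)s\in\Sigma_{8n+9}(A).$$
The lemma results from the identity $1-v^2=(1-t)^2\,\Pi(t)+t^N+v^2(1-s)$.
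\end{proof}

\begin{prop}
\label{open}
If $w\in A$ and $1-16w^2\in\Sigma(A_\Q)$, then $1+2w\in\Sigma_{16n+30}(A)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{oneminus} to $v=2w$, and use the identity
\[1+2w=(1+w-2w^2)^2+w^2(1+2w)^2+2w^2(1-4w^2).\qedhere\]
\end{proof}

\section{Signed sums of squares}
\label{secint}

For a $\Q$-subspace $V\subset A_\Q$, let $Q(V)$ be the additive group generated by the squares of the elements of $V\cap A$. It contains $2hh'$ for all $h,h'\in V\cap A$. In \S\ref{parprod}, we bound the number of squares needed to write its elements. In \S\ref{parmod}, we use this bound to shorten sums of squares modulo $y^2$.

\subsection{Products in almost stable subgroups}
\label{parprod}

We first consider subgroups of a free $\Z[x]$-module.

\begin{lem}
\label{strings}
Let $P\subset F$ be a free $\Z[x]$-submodule. Let $\Lambda\subset P$ be a finitely generated subgroup such that $P/\Lambda$ is torsion-free. Then $\Lambda\Lambda=S\Lambda$ for some subset $S\subset\Lambda$ with at most $4\delta(\Lambda)$ elements.
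\end{lem}

\begin{proof}
Set $\delta:=\delta(\Lambda)$, $C:=\Lambda\Lambda$ and $\Lambda':=\{h\in\Lambda\mid xh\in\Lambda\}$. Multiplication by $x$ embeds $\Lambda/\Lambda'$ in $P/\Lambda$, so $\Lambda/\Lambda'$ is free of rank $\delta$.

Fix a prime $\ell$. We get inclusions $\Lambda'/\ell\subset\Lambda/\ell\subset P/\ell$, the first of which has codimension $\delta$. Define a decreasing filtration by
$$F_0:=\Lambda/\ell\quad\textrm{and}\quad F_{j+1}:=\{h\in\Lambda'/\ell\mid xh\in F_j\},$$
so that $F_1=\Lambda'/\ell$. As $x^jF_j\subset F_0$ and $P/\ell$ is free over $\F_\ell[x]$, degree considerations give $F_j=0$ for large $j$. Multiplication by $x$ induces injections $F_{j+1}/F_{j+2}\to F_j/F_{j+1}$. Choose bases of these quotients by decreasing induction on $j$, each containing the image of the previous one. We obtain a basis of $\Lambda/\ell$ consisting of $\delta$ strings $(b,xb,\dots,x^kb)$, in each of which all terms but the last belong to $\Lambda'/\ell$.

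The product $\Lambda/\ell\times\Lambda/\ell\to C/\ell$ satisfies $(xh)\cdot h'=h\cdot(xh')$ for $h,h'\in\Lambda'/\ell$. So any product of two basis elements is equal to one in which some factor is the first or the last term of a string. We have found $2\delta$ elements of $\Lambda/\ell$ such that any set $S$ of lifts satisfies $C=S\Lambda+\ell C$.

Let $S_1$ be such a set for $\ell=2$. The finitely generated group $C/S_1\Lambda$ is $2$-divisible, hence finite. By the Chinese remainder theorem, there is a set $S_2$ of at most $2\delta$ elements that works for all primes dividing its order at once. Take $S:=S_1\cup S_2$.
\end{proof}

The next lemma accounts for the failure of $A$ to be flat over $\Z[x]$.

\begin{lem}
\label{hull}
There is a subgroup $A\subset A^\sharp\subset F$, with $A^\sharp/A$ finite, such that any finite subset of $A$ is contained in a free $\Z[x]$-submodule of $A^\sharp$.
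\end{lem}

\begin{proof}
Let $A^\sharp$ be the $A$-module of those $a\in F$ such that $Ia\subset A$ for some ideal $I\subset A$ of finite index. The normalization $B$ of $A$ is finite over $A$. Its primes of height $1$ have infinite index, so they contain no such $I$. It follows that $A^\sharp\subset B$. Hence $A^\sharp$ is a finitely generated $A$-module, and $A^\sharp/A$ is finite.

Let $M\subset A$ be a finitely generated $\Z[x]$-submodule, and let $P\subset F$ be its bidual. As $\Z[x]$ is regular of dimension $2$, the module $P$ is projective and $P/M$ is killed by an ideal $J\subset\Z[x]$ of finite index. By Seshadri's theorem \cite{Seshadri}, $P$ is free. By Lemma \ref{coord}, the ideal $JA$ has finite index in $A$. So $P\subset A^\sharp$.
\end{proof}

\begin{prop}
\label{signed}
There exists an integer $m$ with the following property. If $V\subset A_\Q$ is a subspace with $\delta(V)\leq n$, then any element of $Q(V)$ is of the form $\sum_{j=1}^m\pm h_j^2$ with $h_j\in V\cap A$.
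\end{prop}

\begin{proof}
Let $\nu$ be the order of $A^\sharp/A$. Consider $q=\sum_i\pm g_i^2$ with $g_i\in V\cap A$. Let $P\subset A^\sharp$ be a free $\Z[x]$-module containing the $g_i$. It has rank $\leq n$. Fix a basis of $P$, and let $P_d$ be the group of elements whose coordinates have degree $\leq d$, where $d$ is so large that $P_d$ contains the $g_i$.

Set $\Lambda_1:=V\cap P_d$ and $\Lambda_2:=\Lambda_1\cap A$. The group $P/\Lambda_1$ is torsion-free, and $\delta(\Lambda_1)\leq\delta(V)+\delta(P_d)\leq 2n$. The subgroup $\Lambda_2$ has index $\leq\nu$ in $\Lambda_1$. By the theory of elementary divisors, $\Lambda_2=\Lambda\oplus U$, where $\Lambda$ is a direct summand of $\Lambda_1$ and $U$ has rank $\leq\nu$. Then $\delta(\Lambda)\leq 2n+\nu$. Apply Lemma \ref{strings} to $\Lambda$ and add a basis of $U$ to the resulting set. We get $S\subset\Lambda_2$, with at most $8n+5\nu$ elements, such that $\Lambda_2\Lambda_2=S\Lambda_2$.

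Since $q-(\sum_ig_i)^2\in 2\Lambda_2\Lambda_2$, we can write $q=(\sum_ig_i)^2+\sum_{a\in S}2ab_a$ with $b_a\in\Lambda_2$. As $2ab=(a+b)^2-a^2-b^2$, the integer $m:=1+3(8n+5\nu)$ works.
\end{proof}

\subsection{Sums of squares modulo a small element}
\label{parmod}

We use the following theorem of Icaza \cite{Icaza}: for each $r$, there is an integer $g(r)$ such that any sum of squares of integral linear forms in $r$ variables is a sum of $g(r)$ such squares.

\begin{prop}
\label{mody}
Let $y\in A$ be nonzero with $1-4y^2\in\Sigma(A_\Q)$. There is an integer $s$ such that any $f\in\Sigma(A)$ can be written $f=\sigma+y^2q$, with $\sigma\in\Sigma_s(A)$ and $q\in Q(V_f)$.
\end{prop}

\begin{proof}
Set $V:=V_f$ and $W:=y^2V$. One has $yV\subset V$, because
$$Kf-(yh)^2=(Kf-h^2)+(1-y^2)h^2.$$
The dimension of $V/W$ is bounded by an integer $r$ independent of $f$. Indeed, if $y$ is algebraic over $\Q$, then $y^{-1}\in\Q[y]$ and $W=V$. Otherwise, the finitely generated $\Q[y]$-submodules of $V$ are free of rank $\leq[F:\Q(y)]$, and we take $r=2[F:\Q(y)]$. Moreover, $\delta(W)=\delta(V)\leq n$ by Proposition \ref{face}.

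The $\Z$-torsion of the noetherian ring $A/y^2A$ is killed by some integer $N\geq 1$. If $w\in W\cap A$, then $w$ is torsion in this ring, so $Nw=y^2h$ with $h\in V\cap A$. Consequently,
\begin{equation}
\label{negl}
2Nuw=y^2\cdot 2uh\quad\textrm{and}\quad N^2w^2=y^2(yh)^2\quad\textrm{lie in }y^2Q(V)
\end{equation}
for all $u\in V\cap A$ and $w\in W\cap A$.

Write $f=\sum_{i\in I}g_i^2$ with $g_i\in A$. The $g_i$ generate a subgroup $L\subset V\cap A$, which splits as $L=U\oplus(L\cap W)$ with $U$ free of rank $\leq r$. Decompose $g_i=u_i+w_i$ accordingly. Choose $J\subset I$ so that each $u_i$ is congruent modulo $NU$ to $u_j$ for exactly one $j\in J$. Then $|J|\leq N^r$. For $j\in J$, let $w'_j$ be the sum of the $w_i$ over those $i$ with $u_i\equiv u_j$. By (\ref{negl}), we have
$$f\equiv\sum_{i\notin J}u_i^2+\sum_{j\in J}(u_j+w'_j)^2+\Big(\sum_{i\in I}w_i^2-\sum_{j\in J}w_j'^2\Big)\mod y^2Q(V).$$
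The first sum lies in $\Sigma_{g(r)}(A)$, by Icaza's theorem applied in a basis of $U$. The term in parentheses lies in $Q(W)$. By Proposition \ref{signed}, it is a sum of $m$ terms $\pm w^2$ with $w\in W\cap A$. As $-w^2\equiv(N^2-1)w^2$ by (\ref{negl}), it is congruent to an element of $\Sigma_{4m}(A)$. We may thus take $s:=g(r)+N^r+4m$.
\end{proof}

\section{Sums of squares of large length}
\label{seclong}

This section contains our lower bounds, Propositions \ref{long} and \ref{critical}. We let $D_k(u,a)\in\Z[u,a]$ be the Dickson polynomial, defined for $k\geq 1$ by
$$D_k(z+a/z,a)=z^k+(a/z)^k.$$
It is monic of degree $k$ in $u$, it is congruent to $u^k$ modulo $a$, and it satisfies $D_k(2\lambda\cos\theta,\lambda^2)=2\lambda^k\cos k\theta$.

\subsection{Oscillating polynomials}

The next lemma is contained in Robinson's proof of the main theorem of \cite{Robinson} (see also \cite[\S 2]{Serre}). We recall the argument.

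\begin{lem}
\label{Rob}
Let $Z\subset\R$ be a closed semialgebraic set with $\capa(Z)>1$. There is a nonconstant monic $P\in\Z[x]$ such that all $z\in\C$ with $P(z)\in[-4,4]$ lie in $Z$.
\end{lem}

\begin{proof}
An arbitrarily small displacement of the endpoints turns any finite union of nondegenerate compact intervals into the complex preimage of an interval by a real polynomial (\cite{Robinson}, \cite[Theorem 2.1]{Totik}). So $Z$ contains such a preimage $Z_0=T^{-1}([-2\lambda,2\lambda])$ of capacity $>1$, with $T$ monic of some degree $d$. As $\capa(Z_0)=\lambda^{1/d}$, we have $\lambda>1$. After decreasing $\lambda$ slightly and then perturbing $T$, we may assume that $\lambda\in\Q$ and $T\in\Q[x]$.

Set $P_0:=1$ and $P_k:=D_k(T,\lambda^2)$. On $Z_0$, one has $|P_k|\leq 2\lambda^k$. The set $Z_0$ is a union of $kd$ intervals with disjoint interiors, at the two ends of each of which $P_k$ takes the values $2\lambda^k$ and $-2\lambda^k$.

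Let $z=x^d(1+\eta)$, with $\eta\in x^{-1}\Q[[x^{-1}]]$, solve $z+\lambda^2/z=T$. Then $P_k$ is the polynomial part of $x^{kd}(1+\eta)^k$. Fix $h\geq 1$. By the binomial formula, the coefficients of $P_k$ in degrees $\geq(k-h)d$ are integers if $k$ is sufficiently divisible. Subtract from $P_k$ a combination, with coefficients in $[0,1)$, of the monic polynomials $x^iP_j$ with $0\leq i<d$ and $0\leq j<k-h$, so as to get a monic $P\in\Z[x]$. On $Z_0$, we have $|P-P_k|\leq C\lambda^{k-h}$ with $C$ independent of $h$ and $k$. Choose $h$ with $C\leq\lambda^h$, and $k$ with $\lambda^k>4$. Then $P$ takes each value of $[-4,4]$ in the interior of each of the $kd$ intervals. As $\deg(P)=kd$, there are no other preimages.
\end{proof}

\subsection{Totally real fibers}

We need these oscillating polynomials to remain prime in a given cover.

\begin{lem}
\label{prime}
Let $B$ be a normal domain that contains $\Z[x]$ and is finite over it. There is an integer $M$ such that, for all $k\geq 1$, one can find an integer $0\leq c<M$ for which $B/(D_k(x,4)+c)$ is an order in a number field.
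\end{lem}

\begin{proof}
Let $\Gamma$ be the Galois group of a Galois closure of $\Frac(B)/\Q(x)$. The corresponding cover is \'etale over $\Z[x,1/\Delta]$ for some nonzero $\Delta\in\Z[x]$. By Hilbert's irreducibility theorem, there is $a\in\Z$ with $\Delta(a)\neq 0$ such that the decomposition group of $x-a$ is $\Gamma$. By Chebotarev's theorem, there is a finite set $\mathcal L$ of odd primes not dividing $\Delta(a)$ such that each conjugacy class of $\Gamma$ is the Frobenius class of $\mathfrak m_\ell:=(\ell,x-a)$ for some $\ell\in\mathcal L$. Set $M:=4\prod_{\ell\in\mathcal L}\ell^2$.

Choose $c$ so that $G:=D_k(x,4)+c$ satisfies $G(0)\equiv 2\bmod 4$ and $G(a)\equiv\ell\bmod\ell^2$ for $\ell\in\mathcal L$. Then $G$ is Eisenstein at $2$, hence irreducible. As $G\in\mathfrak m_\ell\setminus\mathfrak m_\ell^2$, the $\mathfrak m_\ell$ are regular points of $\Z[x]/(G)$. So the decomposition group of $G$ meets all conjugacy classes of $\Gamma$, and it is equal to $\Gamma$ by Jordan's lemma. Therefore $B_\Q/(G)$ is a field. Finally, $B$ is normal of dimension $2$, hence flat over $\Z[x]$. So $B/(G)$ is finite and flat over $\Z$.
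\end{proof}

\begin{prop}
\label{long}
Let $A$ be a domain that contains $\Z[x]$ and is finite over it. If all points above $[-4,4]$ are real, then $p(A)=+\infty$.
\end{prop}

\begin{proof}
Let $B$ be the normalization of $A$, and let $n$ be its rank over $\Z[x]$. The hypothesis also holds for $B$, since the sets $E'$ associated with $A$ and $B$ are closed and agree outside a finite set. Given a nonzero $f\in\Sigma(\Z[x])$, we construct $G\in\Z[x]$ such that $1+fG^2$ has greater length in $B$ than $f$. Iterating, we get elements of $\Sigma(\Z[x])$ of unbounded length in $B$, hence in $A$.

Take $G=D_k(x,4)+c$ as in Lemma \ref{prime}, with $2^k\geq M$. The roots of $G$ lie in $[-4,4]$, so the order $B/(G)$ is totally real. Suppose that $1+fG^2=\sum_{i=1}^lh_i^2$ with $h_i\in B$. In $B/(G)$, the $h_i$ have all their conjugates in $[-1,1]$, and one of them, say $h_1$, is nonzero. Its norm is a nonzero integer, so it is equal to $\pm1$, and the other $h_i$ vanish. After a change of sign, $h_1=1+Gb_1$ and $h_i=Gb_i$ for $i\geq 2$, with $b_i\in B$. Setting $b:=f-\sum_{i=1}^lb_i^2$, we compute that
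\begin{equation}
\label{eqb}
G^2b=2Gb_1=2(h_1-1).
\end{equation}

At all points above $[-4,4]$, one has $|G|\leq 3\cdot2^k$ and $h_1^2\leq 1+fG^2$. By (\ref{eqb}), $|G^2b|\leq C2^k$ at these points, where $C$ depends only on $f$. The norm $R\in\Z[x]$ of $G^2b$ thus satisfies $|R|\leq(C2^k)^n$ on $[-4,4]$. If $b\neq 0$, then $R$ is a nonzero multiple of $G^{2n}$, so it has degree $\geq 2nk$, and Chebyshev's inequality gives $\max_{[-4,4]}|R|\geq 2^{2nk}$. Choosing $k$ with $2^k>C$ therefore forces $b=0$. Then $b_1=0$ by (\ref{eqb}), and $f=\sum_{i=2}^lb_i^2$ has length $\leq l-1$.
\end{proof}

\subsection{The circle of capacity \texorpdfstring{$1$}{1}}

At the threshold, the size argument above breaks down. For the circle of radius $2$, we use lacunary trigonometric polynomials instead.

\begin{prop}
\label{critical}
The ring $A:=\Z[x,y]/(x^2+y^2-4)$ has infinite Pythagoras number.
\end{prop}

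\begin{proof}
Embed $A$ in $\Z[i][z,z^{-1}]$ by $x=z+z^{-1}$ and $y=i(z-z^{-1})$. Its elements are real-valued on $|z|=1$, and it contains all the $z^k+z^{-k}$. Assume that $p:=p(A)$ is finite. For each integer $M\geq 2$, write
$$\sum_{j=0}^{p}(z^{M^j}+z^{-M^j})^2=\sum_{l=1}^ph_{l,M}^2\quad\textrm{with }h_{l,M}\in A.$$
Integrate over $|z|=1$. The squared moduli of the coefficients of the $h_{l,M}$ add up to $2p+2$, and these coefficients are Gaussian integers. So, for $M$ in an infinite set $\mathcal M$, we have $h_{l,M}=\sum_sc_{l,s}z^{e_{l,s}(M)}$, where the finite set of indices $s$ and the $c_{l,s}$ do not depend on $M$.

In the ultrapower of $\Z$ along a nonprincipal ultrafilter on $\mathcal M$, let $\Gamma$ be the subgroup generated by the sequences $(e_{l,s}(M))_M$ and $\gamma_j:=(M^j)_M$. It is free of finite rank, and $\gamma_0,\dots,\gamma_p$ are linearly independent. The above identities, and the conjugate symmetry of the coefficients of the $h_{l,M}$, pass to the group ring $\C[\Gamma]$. We get real trigonometric polynomials $H_l$ on $\mathrm{Hom}(\Gamma,\R)$ such that
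$$4\sum_{j=0}^p\cos^2\theta(\gamma_j)=\sum_{l=1}^pH_l(\theta)^2.$$
Both sides vanish at a point $\theta$ with $\theta(\gamma_j)=\pi/2$ for all $j$. There, the Hessian of the left side has rank $p+1$, and that of the right side has rank $\leq p$. This is absurd.
\end{proof}

\section{Finiteness of Pythagoras numbers}
\label{secmain}

We now assemble the preceding results. We use Schm\"udgen's theorem over $\Q$ \cite{Powers}: if $f,g_1,\dots,g_l\in\Q[X_1,\dots,X_d]$ and $f$ is positive on the compact set $\{g_1\geq0,\dots,g_l\geq 0\}\subset\R^d$, then $f$ is a combination of products of the $g_i$ with coefficients in $\Sigma(\Q[X_1,\dots,X_d])$.

\subsection{The finiteness theorem}

Here is the form in which we prove Theorem \ref{main1}.

\begin{thm}
\label{main1bis}
Let $A$ be an arithmetic surface. If there exists a nonzero $y\in A$ such that $1-4y^2\in\Sigma(A_\Q)$, then $p(A)<+\infty$.
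\end{thm}

\begin{proof}
Let $n$, $m$ and $s$ be as in Section \ref{secrat}, Proposition \ref{signed} and Proposition \ref{mody}. Fix $f\in\Sigma(A)$.

\vspace{.5em}
\noindent\textit{Step} 1. Two multiples of $f$ have bounded length.

By Propositions \ref{face}, \ref{signed} and \ref{mody}, we have $f=\sigma+y^2(q^+-q^-)$, where $\sigma\in\Sigma_s(A)$ and where $q^+$ and $q^-$ are sums of $m$ squares of elements of $V_f\cap A$. By definition of $V_f$, there is an integer $K_0\geq 1$ with $K_0f-q^-\in\Sigma(A_\Q)$. By Corollary \ref{denom}, there is an even integer $D\geq 2$ such that $D^2f$ and $D^2(K_0f-q^-)$ lie in $\Sigma_{5n}(A)$. Set $K:=D^2K_0$. Then $K^2f\in\Sigma_{5n}(A)$, and
$$(1+Ky^2)f=\sigma+y^2\big(q^++D^2(K_0f-q^-)+(D^2-1)q^-\big)\in\Sigma_{s+5m+5n}(A).$$

\vspace{.5em}
\noindent\textit{Step} 2. Approximation.

Any continuous function on $[-\frac12,\frac12]$ that vanishes at $0$ is a uniform limit of elements of $t\Z[t]$. This observation of P\'al \cite{Pal} is proven by approximating the function by a real polynomial divisible by a high power of $t$, and rounding the coefficients. Apply it to $((1+Kt^2)^{-1/2}-1)/K$. We find $a\in 1+Kt\Z[t]$ such that
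$$\varepsilon:=1-(1+Kt^2)a^2$$
satisfies $|\varepsilon|<\frac12$ on $[-\frac12,\frac12]$. Note that $\varepsilon=Kb$ for some $b\in\Z[t]$.

By Schm\"udgen's theorem over $\Q$, the polynomial $1-4\varepsilon^2$ belongs to $\Sigma(\Q[t])+(1-4t^2)\Sigma(\Q[t])$. So $1-4\varepsilon(y)^2\in\Sigma(A_\Q)$. As $K$ is even, Proposition \ref{open} applies to $w=\varepsilon(y)/2\in A$, and shows that $1+\varepsilon(y)\in\Sigma_{16n+30}(A)$.

\vspace{.5em}
\noindent\textit{Step} 3. Conclusion.

Multiplying the identity $1=(1+\varepsilon)(1-\varepsilon)+\varepsilon^2$ by $f$ gives
$$f=(1+\varepsilon(y))\cdot a(y)^2\cdot(1+Ky^2)f+b(y)^2\cdot K^2f.$$
Hence $p(A)\leq(16n+30)(s+5m+5n)+5n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $A$ has positive characteristic, then $-1\in\Sigma_2(A)$. Any sum of squares is of the form $g^2+2h=g^2+(1+h)^2-(1+h^2)$, so $p(A)\leq 4$.

Otherwise, write $1=h_1^2+h_2^2+\rho$ with $h_1h_2\neq 0$ and $\rho\in\Sigma(A)$. Set $y:=h_1h_2$. Then
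$$1-4y^2=(h_1^2-h_2^2)^2+2(h_1^2+h_2^2)\rho+\rho^2,$$
and Theorem \ref{main1bis} applies.
\end{proof}

\begin{rem}
\label{equiv}
For an arithmetic surface, the hypotheses of Theorems \ref{main1} and \ref{main1bis} are equivalent. Indeed, if $1-4y^2\in\Sigma(A_\Q)$, then $1-16y^4\in\Sigma(A_\Q)$. Lemma \ref{oneminus} with $v=2y^2$ then shows that $1\in y^4+y^4+y^4+y^4+\Sigma(A)$.
\end{rem}

\subsection{Sufficient conditions}

The hypothesis of Theorem \ref{main1bis} can often be checked on real points.

\begin{cor}
\label{cases}
Let $A$ be an arithmetic surface. In each of the following cases, $1$ is a sum of two or more nonzero squares in $A$, and $p(A)<+\infty$.
\begin{enumerate}[label=(\alph*)]
\item The real locus of $A$ is compact, and some nonzero element of $A$ has absolute value $<1$ on it.
\item The ring $A$ contains an algebraic number that is not a totally real algebraic integer, for instance the inverse of a prime number.
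\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{main1bis} and Remark \ref{equiv}, it suffices to find a nonzero $y\in A$ with $1-4y^2\in\Sigma(A_\Q)$.

In case (a), some power $y$ of the given element satisfies $|y|<\frac12$ on the real locus. Schm\"udgen's theorem over $\Q$ applies to $1-4y^2$.

In case (b), let $\alpha$ be the given number, and let $r$ be the number of real embeddings of $\Q(\alpha)$. If $\Z[\alpha]\to\R^r$ were injective with discrete image, then $\Z[\alpha]$ would be a free $\Z$-module of rank $\leq r$, and $\alpha$ would be a totally real algebraic integer. So some nonzero $y\in\Z[\alpha]$ satisfies $|y|<\frac12$ in all real embeddings. Being totally positive, $1-4y^2$ is a sum of squares in $\Q(\alpha)\subset A_\Q$.
\end{proof}

\subsection{The threshold}

It remains to prove the statements of \S\ref{parcap}.

\begin{proof}[Proof of Theorem \ref{main2}]
Assume that $\capa(E)<1$. Then $E$ is compact, and so is the real locus of $A$. By a theorem of Fekete \cite{Fekete}, some nonzero element of $\Z[x]$ has absolute value $<1$ on $E$. Corollary \ref{cases}\,(a) proves (i).

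Assume that $\capa(E')>1$. Apply Lemma \ref{Rob} to $E'$, and set $x':=P(x)$. As $P$ is monic, $A$ is finite over $\Z[x']$. All points at which $x'$ takes a value in $[-4,4]$ are real. Proposition \ref{long} proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Galois}]
For all but finitely many $t\in\R$, the Galois group acts transitively on the points above $t$ and preserves the real ones. So $E\setminus E'$ is finite, and $\capa(E)=\capa(E')$. Theorem \ref{main2}\,(ii) now shows that (i) implies (ii). Fekete's theorem and Corollary \ref{cases}\,(a) show as above that (ii) implies (iii). That (iii) implies (i) is Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{circles}]
Here $E=E'=[-\sqrt d,\sqrt d]$ has capacity $\sqrt d/2$. Use Theorem \ref{main2} if $d\neq 4$, and Proposition \ref{critical} if $d=4$.
\end{proof}

\end{document}
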